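\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{ithm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
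\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ex}{ex}

\title{Central $L$-values for GL$_2$ over ray class fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chinta proved that the analytic rank of a rational elliptic curve over a
cyclotomic field of prime conductor is smaller than the degree of the field by a
fixed power. In this paper, we prove a bound of this kind over an arbitrary number
field $F$, where the unit group has been the main obstacle. We give an explicit
tower of ray class fields, with union the maximal abelian extension of $F$, in
which all but a power-saving proportion of the twists of any cohomological cusp
form of even weight have non-zero central value. We also show that, for suitable
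moduli, almost every ray class twist of an ordinary modular elliptic curve over
$F$ has a non-zero cyclotomic $p$-adic $L$-function. The proof uses Galois
conjugations that change the ramification of a character only above one prime,
together with the equidistribution of Hecke points on automorphic cycles.
\end{abstract}

\section*{Introduction}

The conjecture of Birch and Swinnerton-Dyer predicts that the growth of the rank
of an elliptic curve $E$ in abelian extensions is governed by the twisted central
values $L(E,\chi,1)$. The functional equation can force a zero when $\chi$ is
quadratic, but for a general character one expects the value to be non-zero. Over
$\Q$, a good deal is known in this direction. Rohrlich showed in \cite{Roh84} that
only finitely many characters ramified within a fixed finite set of good primes
give a zero. Chinta showed in \cite{Chi02} that the analytic rank of $E$ over
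$\Q(\mu_q)$ is $O(q^{7/8+\eps})$ for $q$ prime. The exponent has since been lowered
to $7/10$ by Shekhar, Singh and Singh, and Pa\c{s}ol and \c{T}urca\c{s} have
treated composite conductors (see \cite[\S2]{PT26} for both results). All of these
arguments start from the fact that vanishing is preserved by Galois conjugation,
and then estimate the average of the $L$-values over a Galois orbit.

Much less is known over a general number field $F$. A ray class character has to
be trivial on the global units, so that the Galois orbits are typically far too
small for such an average to be computed. Rohrlich proved in \cite{Roh89} that
every cusp form on $\GL_2$ has infinitely many non-vanishing twists of finite
order, and Friedberg and Hoffstein studied quadratic twists in \cite{FH95}. There
are also results in which the ramification is confined to one prime. Kwon and Sun
\cite{KS18} and Xu \cite{Xu26} treat a $\Z_p$-extension ramified at a single prime
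of degree one, where one exists, and a preprint of Van Order \cite{VO14} states an
analogue of \cite{Roh84} for Hilbert modular forms. For a general $F$, however, we
know of no exhausting sequence of ray class groups in which even a positive
proportion of the twists had been shown to be non-zero. In this paper, we prove an
analogue of Chinta's theorem over every number field.

\subsection*{Summary of the results}

Let $F$ be a number field of degree $d$. For an ideal $\ff$, we write $X(\ff)$ for
the group of characters of the narrow ray class group modulo $\ff$, and $h(\ff)$
for its order. Let $\pi$ be a unitary cuspidal automorphic representation of
$\GL_2$ over $F$. We say that $\pi$ has \emph{even weight} if it is cohomological
with all weights even (see Definition \ref{def:even}). The main example is the
representation attached to a modular elliptic curve; throughout, the word
`modular' includes the requirement that this representation be cuspidal.

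\begin{defn*}
For $x\geq 1$, let $\fr_x$ be the least common multiple of all ideals of odd norm
at most $x$, and put
\[
\ff_x = 2^{\lfloor x/(500d^2)\rfloor}\,\fr_x.
\]
Let $F_x$ be the narrow ray class field of $F$ modulo $\ff_x$.
\end{defn*}

The fields $F_x$ increase with $x$, and their union is the maximal abelian
extension of $F$. Our main result is the following (see Theorem \ref{thm:main} for
more general moduli).

\begin{ithm}\label{ithm:rank}
There is a constant $\delta>0$, depending only on $d$, such that for every $\pi$ of
even weight we have
\[
\#\{\chi\in X(\ff_x) : L(\half,\pi\otimes\chi)=0\}\ \ll_{F,\pi}\ h(\ff_x)^{1-\delta}.
\]
Moreover, every modular elliptic curve $E$ over $F$ satisfies
\[
\ord_{s=1}L(E/F_x,s)\ \ll_{F,E}\ [F_x:F]^{1-\delta}.
\]
\end{ithm}

There is no hypothesis on the signature of $F$, on the level of $\pi$, or on the
rank of $E$ over $F$. Since $F$ is arbitrary, the theorem also has consequences for
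curves over $\Q$. We deduce in Corollary \ref{cor:solv} that for any $E/\Q$ without
complex multiplication, the maximal solvable extension of $\Q$ is exhausted by
Galois number fields $M$ over which $E$ has analytic rank $o([M:\Q])$.

The same method gives information about the cyclotomic $\Z_p$-extension of $F$,
for any prime $p$. We call its finite order characters \emph{cyclotomic}.

\begin{ithm}\label{ithm:cyc}
There is a constant $\delta>0$, depending only on $d$ and $p$, with the following
property. Let $\pi$ be any unitary cuspidal representation, and let $\fq$ be an
ideal prime to $p$, to the conductor of $\pi$ and to the different of $F$. Then for
all but $O_{F,\pi,p}(N\fq^{1-\delta})$ characters $\eta\in X(\fq)$, there is a
cyclotomic character $\psi$, ramified at every prime above $p$, such that
$L(\half,\pi\otimes\eta\psi)\neq0$.
\end{ithm}

For an ordinary modular elliptic curve, it follows that the conclusion of
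Rohrlich's finiteness theorem holds for all these twists $\eta$ (Corollary
\ref{cor:padic}).

We briefly describe the argument. As in \cite{Roh89}, we use a modulus whose main
part $\fq$ has a very small unit image, so that it carries almost $N\fq$
characters. The Galois orbits of these characters are tiny, and we do not try to
average over a single one. Instead, the power of $p$ in the modulus supplies
conjugations that alter the ramification of $\chi$ only above $p$. One zero then
gives rise to a whole coset of zeros $\chi\rho^j$, where $\rho$ has small conductor
and large order. Averaging over $j$ restricts the approximate functional equation
to thin sets of ideals. We show that everything except its leading term is then
small \emph{in mean square}, as the component of $\chi$ at $\fq$ varies. The terms of
norm up to about $N\fq$ are handled by the large sieve. The remaining terms are
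integrals of a single cusp form of small Petersson norm over automorphic cycles,
and we bound them using the equidistribution of Hecke points. The gain is a power
of the order of $\rho$, which outweighs the loss coming from the units.

\subsection*{Structure of the paper}

Sections \ref{sec:notation} and \ref{sec:L} collect what we need about characters,
$L$-functions and root numbers. The two mean square estimates are proved in
Sections \ref{sec:short} and \ref{sec:long}, and are combined in Section
\ref{sec:count} to count cosets of zeros. We deduce the theorems above in Section
\ref{sec:main}, and discuss the limits of the method in Section \ref{sec:remarks}.

\section{Notation and Hecke characters}\label{sec:notation}

\subsection{Notation}

We write $\OO$, $\fd$, $h^+$ and $\A$ for the ring of integers, the different, the
narrow class number and the adeles of $F$. Ideals are non-zero and integral unless
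we say otherwise, $N$ is the absolute norm, and $\varphi(\fr)$ and $\ex(\fr)$ are
the order and the exponent of $(\OO/\fr)^\times$. A finite place $v$ has prime ideal
$\fp_v$ and uniformiser $\varpi_v$. We put $\OO_\fq=\prod_{v\mid\fq}\OO_v$. Let
$F_\infty^+$ be the identity component of $F_\infty^\times$, and let
$e_F=\prod_v e_{F,v}$ be the standard character of $\A/F$. We fix finite ideles
$t_1,\dots,t_{h^+}$ whose ideals $\fc_i$ represent the narrow class group.

Fix a prime $p$ and a unitary cuspidal automorphic representation $\pi$ of
$\GL_2(\A)$, with conductor $\fn$ and central character $\omega$. Let $S$ be the set
of finite places dividing $p\fn\fd$. Implied constants may depend on $F$, $\pi$ and
$p$, and on the arbitrarily small number $\eps>0$, whose value may change from line
to line. We use the constants
\begin{equation}\label{eq:constants}
\beta=\frac{1}{30000\,p\,d^2},\qquad \alpha=\frac{\beta}{6d}.
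\end{equation}
Finally, fix a smooth function $V:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and
$0$ on $[2,\infty)$, and put $G(y)=V(y)-V(2y)$. Thus $G$ is supported in $[1/2,2]$.

\subsection{Ray class characters}

All Hecke characters will have finite order. For a character $\mu$ of $F_v^\times$
or $\OO_v^\times$, we write $a(\mu)$ for its conductor exponent. Since $\OO^\times$
can be generated by $d$ elements, its image modulo $\fq$ has order at most
$\ex(\fq)^d$. Hence
\begin{equation}\label{eq:classno}
\varphi(\fq)\ex(\fq)^{-d}\ \leq\ h(\fq)\ \leq\ h^+N\fq .
\end{equation}

\begin{defn}
Let $\kappa=(\kappa_v)$ be a character of $\prod_{v\in S}\OO_v^\times$, and let $\fq$
be an ideal prime to $S$. We write $X(\kappa,\fq)$ for the set of Hecke characters
that restrict to $\kappa$ and whose conductor away from $S$ is exactly $\fq$. For a
positive integer $k$ prime to $p$, we write $\kappa^{(k)}$ for the character obtained
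from $\kappa$ by replacing $\kappa_v$ with $\kappa_v^k$ at each $v\mid p$.
\end{defn}

The letter $\rho$ will always denote a Hecke character that is trivial on
$F_\infty^\times$ and unramified outside $p$, and $r$ will be its order. Whenever we
write $\rho(\fa)$, the ideal $\fa$ is understood to be prime to $p$.

\begin{defn}
We say that $\rho$ is \emph{$Z$-separating} if $\rho(\fa)\neq\rho(\fb)$ for all ideals
$\fa,\fb$ with $N\fa<N\fb\leq Z$.
\end{defn}

\subsection{Cyclotomic characters}\label{sec:cyc}

Let $\Gamma\cong\Z_p$ be the quotient of $\Z_p^\times$ by its torsion subgroup. A
character $\psi$ of $\Gamma/\Gamma^{p^j}$ defines a cyclotomic Hecke character, also
written $\psi$, by $\psi(\fa)=\psi(N\fa)$. It is trivial on $F_\infty^\times$ and its
conductor divides $p^{j+2}$. For $v\mid p$ and $y\in\Z_p^\times$, we have
$\psi_v(y)=\psi(y)^{-[F_v:\Q_p]}$.

Define the \emph{index} of a non-trivial element of $\Gamma$ to be the index of the
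closed subgroup it generates. For $j\geq2$, the element $1+p^j$ has index less than
$p^j$. The next observation is familiar from \cite{Roh84}.

\begin{lem}\label{lem:index}
If $a,b\leq Z$ are distinct positive integers prime to $p$, then $a/b$ has index less
than $Z^{2p}$.
\end{lem}

\begin{proof}
If $a/b\in\Gamma^{p^j}$, then $p^j$ divides the non-zero integer
$a^{2(p-1)}-b^{2(p-1)}$.
\end{proof}

\section{$L$-functions and root numbers}\label{sec:L}

\subsection{Dirichlet coefficients}

For a Hecke character $\chi$, write the finite part of the standard $L$-function as
\[
L(s,\pi\otimes\chi)=\sum_\fa\lambda_\chi(\fa)N\fa^{-s}.
\]
By \cite{BB11}, its local parameters at any prime $\fp$ have absolute value at most
$N\fp^{\theta}$, where $\theta=7/64$. Define a multiplicative function $b$ by
\[
b(\fp^k)=|\lambda_1(\fp^k)|\quad(\fp\notin S),\qquad
b(\fp^k)=(k+1)N\fp^{k\theta}\quad(\fp\in S).
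\]
Then $|\lambda_\chi(\fa)|\leq b(\fa)$ for every $\chi$, and
\begin{equation}\label{eq:fourth}
\sum_{N\fa\leq M}b(\fa)^4\ll M^{1+\eps}.
\end{equation}
Indeed, it suffices to see that the Euler product of $\sum b(\fa)^4N\fa^{-s}$
converges for $s>1$. The primes in $S$ and the proper prime powers are harmless
because $\theta<1/8$. For $\fp\notin S$, the number $b(\fp)^2-1$ is a Hecke eigenvalue
of the adjoint lift of $\pi$ \cite{GJ78}, so the sum over these primes converges by
Rankin--Selberg theory \cite{JS81}.

\subsection{Algebraicity}

\begin{defn}\label{def:even}
We say that $\pi$ has \emph{even weight} if $\omega$ is trivial on $F_\infty^\times$
and, for each $v\mid\infty$, there is an even integer $k_v\geq2$ such that $\pi_v$ is
the discrete series of weight $k_v$ (for $v$ real) or the principal series
attached to the characters $(z/|z|)^{\pm(k_v-1)}$ (for $v$ complex).
\end{defn}

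Such a $\pi$ is cohomological, and $s=1/2$ is critical for all its finite order
twists. The following is a consequence of Hida's algebraicity theorem
\cite[Theorem 8.1]{Hid94}; see also \cite{Rag16}, and \cite[\S5]{BW19} for a
formulation in terms of automorphic cycles.

\begin{thm}\label{thm:hida}
Suppose that $\pi$ has even weight. There is a number field $\mathbb{K}\subset\C$ such
that, for every $\chi$ and every $\sigma\in\mathrm{Aut}(\C/\mathbb{K})$, we have
$L(\half,\pi\otimes\chi)=0$ if and only if $L(\half,\pi\otimes(\sigma\circ\chi))=0$.
\end{thm}

Choose $f_\pi\geq1$ with $\mathbb{K}\cap\Q^{\mathrm{ab}}\subset\Q(\mu_{f_\pi})$. Every
automorphism of $\Q^{\mathrm{ab}}$ fixing $\mu_{f_\pi}$ extends to an element of
$\mathrm{Aut}(\C/\mathbb{K})$, so we obtain:

\begin{cor}\label{cor:galois}
Suppose that $\pi$ has even weight and $L(\half,\pi\otimes\chi)=0$. If $k$ is prime to
the order of $\chi$ and $k\equiv1\pmod{f_\pi}$, then $L(\half,\pi\otimes\chi^k)=0$.
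\end{cor}

We will not need any hypothesis on the weight until Section \ref{sec:main}.

\subsection{Root numbers}

Let $v\in S$. We recall two facts about local constants, which we evaluate at
$s=1/2$ with respect to $e_{F,v}$.
\begin{itemize}
\item[(a)] There is an integer $A$ such that if $a(\mu)\geq A$, then
$L(s,\pi_v\otimes\mu)=1$ and
$\epsilon(\pi_v\otimes\mu)=\epsilon(\mu)\epsilon(\mu\omega_v)$, and $\pi_v\otimes\mu$
has conductor exponent $2a(\mu)$ \cite[Proposition 3.8]{JL70}.
\item[(b)] Suppose $a(\mu)\geq2$, and choose $c\in F_v^\times$ with
$\mu(1+y)=e_{F,v}(cy)$ whenever $v(y)\geq a(\mu)/2$. If $2a(\nu)<a(\mu)$, then
$\epsilon(\mu\nu)=\nu(c)^{-1}\epsilon(\mu)$ \cite[Lemme 4.16]{Del73}.
\end{itemize}
We fix one $A\geq2$ that works for all $v\in S$ and exceeds every $2a(\omega_v)$.

\begin{defn}
A pair $(\kappa,\rho)$ is \emph{stable} if $a(\kappa_v)\geq A$ and
$a(\kappa_v)>2a(\rho_v)$ for all $v\mid p$. Its \emph{size} $K$ is the norm of the
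conductor of $\kappa$.
\end{defn}

For a stable pair, the conductor of $\rho$ has norm at most $K$, so $r\ll K$. The
pairs $(\kappa^{(k)},\rho)$ are again stable, of the same size. Write $w(\chi)$ for the
global root number of $\pi\otimes\chi$.

\begin{lem}\label{lem:root}
Let $(\kappa,\rho)$ be stable of size $K$. There exist an ideal $\fn_\kappa$ of norm
$O(K^2)$ and a value $\zeta(\kappa,\fq)$ of $\rho$ such that, for all
$\chi\in X(\kappa,\fq)$ and $j\in\Z$:
\begin{itemize}
\item[(i)] $\lambda_{\chi\rho^j}(\fa)=\lambda_\chi(\fa)\rho(\fa)^j$ if $\fa$ is prime to
$p$, and $\lambda_{\chi\rho^j}(\fa)=0$ otherwise;
\item[(ii)] $\pi\otimes\chi\rho^j$ has conductor $\fn_\kappa\fq^2$;
\item[(iii)] $w(\chi\rho^j)=\zeta(\kappa,\fq)^jw(\chi)$.
\end{itemize}
Moreover, we may take $\zeta(\kappa^{(k)},\fq)=\rho(k^2\OO)\,\zeta(\kappa,\fq)$.
\end{lem}

\begin{proof}
Parts (i) and (ii) follow from (a), since $a(\chi_v\rho_v^j)=a(\kappa_v)$ for $v\mid p$
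and $\rho$ is unramified elsewhere. At a finite place $v\nmid p$, twisting by
$\rho_v$ multiplies the local constant by $\rho_v(\varpi_v)$ raised to the power
$v(\fn_\kappa\fq^2\fd^2)$. At $v\mid p$, by (a) and (b), it multiplies the local
constant by $\rho_v(c_v)^{-2}$, where $c_v$ depends only on $\kappa_v$. The infinite
places are unaffected. Let $\zeta(\kappa,\fq)$ be the product of these factors; this
gives (iii). Passing to $\kappa^{(k)}$ replaces $c_v$ with $kc_v$ and changes nothing
else. The last claim follows, as $\prod_{v\mid p}\rho_v(k)^{-1}=\rho(k\OO)$.
\end{proof}

\subsection{An identity for cosets of zeros}

\begin{lem}\label{lem:afe}
Let $(\kappa,\rho)$ be stable, and let $X,Y>0$ satisfy $XY=N(\fd^2\fn_\kappa\fq^2)$.
Suppose that $\chi\in X(\kappa,\fq)$ and that $L(\half,\pi\otimes\chi\rho^j)=0$ for all
$j$. Then
\[
\sum_{\rho(\fa)=1}\frac{\lambda_\chi(\fa)}{N\fa^{1/2}}V\Big(\frac{N\fa}{X}\Big)
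=w(\chi)\sum_{\rho(\fa)=\zeta(\kappa,\fq)}
\frac{\overline{\lambda_\chi(\fa)}}{N\fa^{1/2}}V^*\Big(\frac{N\fa}{Y}\Big),
\]
where $V^*$ depends only on $\pi_\infty\otimes\chi_\infty$ and satisfies
$V^*(y)\ll_c y^{-c}$ for every $c>0$.
\end{lem}

\begin{proof}
The Mellin transform $\widehat V(s)$ decays rapidly in vertical strips, and its
only pole is a simple one at $0$, of residue $1$. Integrate
$\widehat V(s)X^sL(\half+s,\pi\otimes\chi\rho^j)$ over the line $\mathrm{Re}(s)=2$, move
the line to $\mathrm{Re}(s)=-2$, and apply the functional equation. The residue at
$0$ vanishes by hypothesis, so
\[
\sum_\fa\frac{\lambda_{\chi\rho^j}(\fa)}{N\fa^{1/2}}V\Big(\frac{N\fa}{X}\Big)
=w(\chi\rho^j)\sum_\fa\frac{\overline{\lambda_{\chi\rho^j}(\fa)}}{N\fa^{1/2}}
V^*\Big(\frac{N\fa}{Y}\Big),
\]
with
\[
V^*(y)=\frac1{2\pi i}\int_{(2)}\widehat V(-s)\,
\frac{L(\half+s,\widetilde\pi_\infty\otimes\overline\chi_\infty)}
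{L(\half-s,\pi_\infty\otimes\chi_\infty)}\,y^{-s}\,ds .
\]
The integrand is holomorphic for $\mathrm{Re}(s)>0$, which gives the bound on $V^*$.
Now average over $j$ modulo $r$ and use Lemma \ref{lem:root}.
\end{proof}

\section{Short sums and the large sieve}\label{sec:short}

In this section and the next two, $\fq$ is an ideal prime to $S$ and $Q=N\fq$. We
start with the large sieve inequality for a single modulus.

\begin{lem}\label{lem:sieve}
For any $\kappa$, any $M\geq1$ and any complex numbers $z_\fa$, we have
\[
\sum_{\chi\in X(\kappa,\fq)}\Big|\sum_{N\fa\leq M}z_\fa\lambda_\chi(\fa)\Big|^2
\ll(Q+M)\sum_{N\fa\leq M}|z_\fa|^2b(\fa)^2 .
\]
\end{lem}

\begin{proof}
Fix $\chi_0\in X(\kappa,\fq)$, and write $\chi=\chi_0\eta$ with $\eta\in X(\fq)$. Then
$\lambda_\chi(\fa)=\lambda_{\chi_0}(\fa)\eta(\fa)$ if $\fa$ is prime to $\fq$, and
$\lambda_\chi(\fa)=0$ otherwise. We may restrict $\fa$ to the narrow class of one
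$\fc_i$. By the unit theorem, we can then write $\fa=\xi\fc_i$ with $\xi$ totally
positive and all its conjugates $O(M^{1/d})$. We have
$\eta(\fa)=\eta(t_i)\eta((\xi t_i)_\fq)^{-1}$, where $(\xi t_i)_\fq\in\OO_\fq^\times$.

Each character of $(\OO/\fq)^\times$ arises from at most $h^+$ characters $\eta$. We
extend the outer sum to all characters of this group and apply orthogonality.
By Cauchy--Schwarz, it remains to show that at most $O(1+M/Q)$ of the elements $\xi$
give any one class modulo $\fq$. The difference of two such elements is a non-zero
element of $\fq\fc_i^{-1}$, and so has a conjugate of size $\gg Q^{1/d}$. The claim
follows by comparing volumes.
\end{proof}

Next, we show that a fibre of $\rho$ carries little of the weight $b(\fa)^2/N\fa$,
once the smallest ideals are removed. To pass from long ranges to short ones we
take products of ideals. This device is used over $\Q$ in \cite[\S3.3]{PT26}, following
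Shekhar, Singh and Singh.

\begin{lem}\label{lem:fibre}
Let $(\kappa,\rho)$ be stable of size $K$, with $K^3\leq Q$ and $r\geq Q^\alpha$. Then,
uniformly in $\zeta$,
\[
\sum_{\substack{Q^\alpha<N\fa\leq Q^2\\ \rho(\fa)=\zeta}}\frac{b(\fa)^2}{N\fa}
\ll Q^{-\alpha^2/4+\eps}.
\]
\end{lem}

\begin{proof}
Let $c(M)$ be the largest number of ideals of norm at most $M$ in a fibre of $\rho$.
If $\rho^j\neq1$, then Mellin inversion and the convexity bound on the line
$\mathrm{Re}(s)=1/2$ give $\sum_\fa\rho(\fa)^jV(N\fa/M)\ll(KM)^{1/2}$. Since $r\ll K$,
orthogonality shows that
\[
c(M)\ll M/r+(KM)^{1/2}\ll M/r\qquad\text{for }M\geq Q .
\]
Now let $Q^\alpha\leq M\leq2Q^2$, and put $l=\lceil1/\alpha\rceil\leq2/\alpha$. All
products of $l$ ideals from one fibre lie in a single fibre, so the divisor bound
gives
\[
c(M)^l\ll Q^\eps c(M^l)\ll Q^{\eps-\alpha}M^l .
\]
Thus $c(M)\ll Q^{\eps-\alpha^2/2}M$. The lemma follows on splitting the sum into
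dyadic ranges, and using Cauchy--Schwarz and \eqref{eq:fourth} in each.
\end{proof}

\section{Automorphic cycles, Hecke points and long sums}\label{sec:long}

The two sums in Lemma \ref{lem:afe} cannot both have length at most $Q$, and
beyond this length Lemma \ref{lem:sieve} loses more than we can gain from $\rho$. The
purpose of this section is to prove the following substitute. Define
\[
A_M(\chi)=\sum_{\rho(\fa)=1}\frac{\lambda_\chi(\fa)}{N\fa^{1/2}}\,
G\Big(\frac{N\fa}{M}\Big).
\]

\begin{prop}\label{prop:long}
Let $(\kappa,\rho)$ be stable of size $K$, with $K^{250d}\leq Q$. If $Q\leq M\ll K^2Q$,
then
\[
\sum_{\chi\in X(\kappa,\fq)}|A_M(\chi)|^2\ll Q^{1+\eps}/r .
\]
\end{prop}

We put $\mathbf{a}(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$ and
$\mathbf{n}(y)=\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$. Let
$\varpi_\fq=(\varpi_v^{v(\fq)})_{v\mid\fq}$. The images of the map
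$y\mapsto\mathbf{a}(y)\mathbf{n}(\varpi_\fq^{-1})$ are the automorphic cycles of
\cite{Dim13} and \cite[\S4]{BW19}, and we will write $A_M(\chi)$ as an integral over
them. Estimating such torus periods by equidistribution is an approach developed
by Venkatesh in \cite{Ven10}.

\subsection{Choice of cusp forms}

We specify smooth vectors $\Phi_1,\dots,\Phi_{h^+}$ in $\pi$ through the Kirillov
model. Recall that a vector $\Phi$ with Kirillov function $W$ satisfies
$\Phi(\mathbf{a}(y))=\sum_{\xi\in F^\times}W(\xi y)$, and that $\mathbf{n}(c)$ multiplies
$W(y)$ by $e_F(cy)$. The local Kirillov models contain all smooth functions of
compact support (see \cite[\S2]{JL70} and \cite[\S3]{JS81}).
\begin{itemize}
\item Fix a smooth function $\vartheta$ of compact support on $F_\infty^+/\R_{>0}$
whose translates by the totally positive units sum to $1$. Take
$W_\infty(y)=G(|y|)\vartheta(y)$ on $F_\infty^+$, extended by zero.
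\item At a finite place $v\notin S$, take the spherical function, given by
$W_v(y)=|y|^{1/2}\lambda_1(\fp_v^{v(y)})$ on $\OO_v$ and by zero elsewhere.
\item At $v\in S$ with $v\nmid p$, take
$W_v(y)=\chi_v(y)^{-1}|y|^{1/2}\lambda_\chi(\fp_v^{v(y)})$ on $\OO_v$ and zero
elsewhere, for any $\chi\in X(\kappa,\fq)$. This comes from the new vector of
$\pi_v\otimes\chi_v$, and depends only on $\kappa_v$.
\item On $\prod_{v\mid p}F_v^\times$, take $W_p(y)=\kappa(y)^{-1}$ if $y\in\OO_p^\times$
and $\rho(y)=\rho(t_i)$, and zero otherwise.
\end{itemize}
Let $\Phi_i$ be the resulting vector. It does not depend on $\chi$. We write
$\|\cdot\|$ for the $L^2$-norm with respect to the invariant probability measure on
$\PGL_2(F)\backslash\PGL_2(\A)$.

\begin{lem}\label{lem:vector}
The forms $\Phi_i$ have the following properties.
\begin{itemize}
\item[(i)] $\|\Phi_i\|^2\ll1/r$.
\item[(ii)] $\Phi_i$ and its first derivatives at infinity are uniformly $O(K)$.
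\item[(iii)] $\Phi_i$ is invariant under a principal congruence subgroup $J$ of
$\GL_2(\widehat\OO)$, of level supported on $S$ and of index $O(K^8)$.
\end{itemize}
\end{lem}

\begin{proof}
The components outside $S$ are fixed, so $\|\Phi_i\|^2$ is a fixed multiple of the
product of the integrals $\int|W(y)|^2d^\times y$ of the components at $S$. Those
away from $p$ are $O(1)$, since $\theta<1/2$. The restriction of $\rho$ to
$\OO_p^\times$ has order at least $r/h^+$, so the support of $W_p$ has measure
$O(1/r)$. This gives (i).

Let $S'$ be the set of $v\in S$ with $a(\kappa_v)\geq A$, and let $\fm$ be the part of
the conductor of $\kappa$ supported on $S'$. The set $S'$ contains the places above
$p$. The component of $W$ at $S'$ is supported on units, periodic modulo $\fm$, and
bounded by $1$. Expanding it in additive characters, we obtain
\[
\Phi_i=\sum_{c}\gamma_c\,\pi(\mathbf{n}(c))\Phi^0,\qquad|\gamma_c|\leq1,
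\]
where $c$ runs over at most $K$ elements of $\prod_{v\in S'}(\fm\fd)^{-1}\OO_v$. Here
$\Phi^0$ is obtained from $\Phi_i$ by replacing the component at $S'$ with the
characteristic function of the units. There are only finitely many possibilities
for $\Phi^0$, and each of them is bounded together with its derivatives, being a
smooth cusp form. This gives (ii). It also shows that we may take $J$ to have
level $\fm^2$ times a fixed ideal supported on $S$, which gives (iii).
\end{proof}

\subsection{An integral formula}

Let $y_i=(N\fc_i/M)^{1/d}$, viewed as a scalar in $F_\infty^+$, and let $du$ be the
Haar probability measure on $\OO_\fq^\times$.

\begin{lem}\label{lem:integral}
For each $\chi\in X(\kappa,\fq)$ there is a number $g(\chi)$, with
$|g(\chi)|\geq Q^{-1/2}$, such that
\[
g(\chi)A_M(\chi)=\sum_{i=1}^{h^+}\int_{\OO_\fq^\times}
\Phi_i\big(\mathbf{a}(y_it_iu)\mathbf{n}(\varpi_\fq^{-1})\big)\chi(t_iu)\,du .
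\]
\end{lem}

\begin{proof}
Insert the Fourier expansion of $\Phi_i$. Only totally positive $\xi$ occur, and for
these $\chi(t_iu)$ is the product of the values $\chi_v((\xi t_iu)_v)$ over the finite
places. The term of index $\xi$ therefore factorises. Put $\fa=\xi\fc_i$ and
$y=\xi t_i$.

A finite place $v\nmid p\fq$ contributes $|y|_v^{1/2}\lambda_\chi(\fp_v^{v(y)})$ if
$v(y)\geq0$, and zero otherwise. The places above $p$ contribute zero unless $\fa$ is
prime to $p$. In that case $\rho(t_i)=\rho(y_p)\rho(\fa)$, so they contribute $1$ if
$\rho(\fa)=1$ and zero if not. Since $\chi$ is primitive at $\fq$, the integral over
$u$ vanishes unless $y_\fq$ is a unit, and then equals the normalised Gauss sum
\[
g(\chi)=\int_{\OO_\fq^\times}\chi(u)e_F(u\varpi_\fq^{-1})\,du,\qquad
|g(\chi)|=Q^{1/2}/\varphi(\fq).
\]
Finally, the sum of $W_\infty(\xi y_i)$ over all totally positive $\xi$ with
$\xi\fc_i=\fa$ is $G(N\fa/M)$. Summing over $i$ gives the result.
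\end{proof}

\subsection{Equidistribution of Hecke points}

Let $T_\fq$ be the Hecke operator that averages a function over the
$Q\prod_{\fp\mid\fq}(1+N\fp^{-1})$ cosets in
$\GL_2(\OO_\fq)\mathbf{a}(\varpi_\fq)\GL_2(\OO_\fq)/\GL_2(\OO_\fq)$. The next lemma is a
version of the equidistribution theorem of Clozel, Oh and Ullmo \cite{COU01}. We
include a proof, as we need uniformity in the level and in the base point.

\begin{lem}\label{lem:hecke}
For every idele $z$ with $|z|\leq1$, we have
\[
\big(T_\fq|\Phi_i|^2\big)(\mathbf{a}(z))\ll\|\Phi_i\|^2+K^6|z|^{-9}Q^{-1/(9d)} .
\]
\end{lem}

\begin{proof}
Write $|\Phi_i|^2=f_0+f_1$, where $f_0$ is the projection to the span of the
characters $\nu\circ\det$ with $\nu^2=1$. The coefficient of $\nu\circ\det$ is at most
$\|\Phi_i\|^2$ in absolute value, and it vanishes unless $\pi\otimes\nu\cong\pi$. Only
finitely many $\nu$ have this property, so $T_\fq f_0\ll\|\Phi_i\|^2$ everywhere.

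The function $f_1$ lies in the cuspidal and continuous spectrum. There, the
eigenvalues of $T_\fq$ are $O(Q^{-1/2+\theta+\eps})$. Hence
$\|T_\fq f_1\|\ll K^2Q^{-1/3}$, by Lemma \ref{lem:vector}(ii).

For $0<\tau\leq1$, let $\Omega_\tau\subset\PGL_2(\A)$ be the product of the image of $J$
with the ball of radius $\tau$ about the identity in $\PGL_2(F_\infty)$. Its volume
is $\gg\tau^{3d}K^{-8}$. By Lemma \ref{lem:vector}, the function $T_\fq|\Phi_i|^2$
varies by $O(K^2\tau)$ on $\mathbf{a}(z)\Omega_\tau$.

We claim that the map from $\mathbf{a}(z)\Omega_\tau$ to $\PGL_2(F)\backslash\PGL_2(\A)$
has fibres of size $O(|z|^{-18})$. Up to $F^\times$ and a fixed compact set, $z$ is
the scalar $z_\infty=|z|^{1/d}\in F_\infty^+$. So it suffices to count the rational
points of $\mathbf{a}(z_\infty)\Omega\,\mathbf{a}(z_\infty)^{-1}$, for a fixed compact set
$\Omega$. In the adjoint representation, each of the nine entries of such a point
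lies in a fixed fractional ideal and has all its conjugates $O(|z|^{-2/d})$. There
are $O(|z|^{-2})$ possibilities for each entry, which proves the claim.

Averaging over $\mathbf{a}(z)\Omega_\tau$ and applying Cauchy--Schwarz, we find that
\[
\big(T_\fq|\Phi_i|^2\big)(\mathbf{a}(z))\ll\|\Phi_i\|^2+K^2\tau+
\big(|z|^{-18}\tau^{-3d}K^8\big)^{1/2}K^2Q^{-1/3}.
\]
Now take $\tau=Q^{-1/(9d)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:long}]
At most $h^+$ elements of $X(\kappa,\fq)$ have the same restriction to
$\OO_\fq^\times$. By Lemma \ref{lem:integral} and Bessel's inequality,
\[
\sum_{\chi\in X(\kappa,\fq)}|A_M(\chi)|^2\ll Q\sum_{i}\int_{\OO_\fq^\times}
\big|\Phi_i\big(\mathbf{a}(y_it_iu)\mathbf{n}(\varpi_\fq^{-1})\big)\big|^2du .
\]
Put $z_i=y_it_i\varpi_\fq^{-1}$, so that $|z_i|=Q/M$ and $K^{-2}\ll|z_i|\leq1$. We have
\[
\mathbf{a}(y_it_iu)\mathbf{n}(\varpi_\fq^{-1})=\mathbf{a}(z_i)
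\begin{pmatrix}\varpi_\fq&u\\0&1\end{pmatrix}\mathbf{a}(u).
\]
As $u$ runs over $(\OO/\fq)^\times$, the middle matrices give $\varphi(\fq)$ distinct
cosets among those defining $T_\fq$. By positivity, the $i$th integral is therefore
\[
\ll Q^\eps\big(T_\fq|\Phi_i|^2\big)(\mathbf{a}(z_i))
\ll Q^\eps\big(r^{-1}+K^{24}Q^{-1/(9d)}\big),
\]
by Lemmas \ref{lem:vector}(i) and \ref{lem:hecke}. Since $K^{250d}\leq Q$, we have
$K^{24}Q^{-1/(9d)}\leq K^{-1}\ll r^{-1}$.
\end{proof}

\section{A counting theorem}\label{sec:count}

We can now bound the number of cosets of zeros. One difficulty remains: the dual
sum in Lemma \ref{lem:afe} might contain an ideal of very small norm, and would then
not be small. We avoid this by replacing $\kappa$ with a suitable $\kappa^{(k)}$, which
moves the dual sum to another fibre of $\rho$.

\begin{thm}\label{thm:count}
Let $\fq$ be prime to $S$, with $Q=N\fq$ sufficiently large. Let $(\kappa,\rho)$ be a
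stable pair of size $K$, and let $t\geq1$ be an integer. Suppose that
\[
K^{250d}\leq Q,\qquad p^t\leq Q^\alpha,\qquad\rho\text{ is $Q^\beta$-separating}.
\]
Then there is a non-empty open subset $\mathcal{U}$ of $1+p^t\Z_p$ such that, for
every positive integer $k\in\mathcal{U}$,
\[
\#\big\{\chi\in X(\kappa^{(k)},\fq):L(\half,\pi\otimes\chi\rho^j)=0
\text{ for all }j\big\}\ll Q^{1-\alpha^2/5}.
\]
\end{thm}

\begin{proof}
Put $Z=Q^\alpha$, and consider the integers $k_i=1+p^ti$ with $0\leq i\leq Z^{3/2}$.
They are at most $Z^3$, so the ideals $k_i^2\OO$ have distinct norms, all at most
$Z^{6d}=Q^\beta$. The values $\rho(k_i^2\OO)$ are therefore distinct. In particular
$r\geq Z$. There are only $O(Z)$ ideals of norm at most $Z$, so by Lemma
\ref{lem:root} we can choose $i$ such that $\zeta=\zeta(\kappa^{(k_i)},\fq)$ is not the
value of $\rho$ at any of them. The value $\rho(k^2\OO)$ is a $p$-adically locally
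constant function of $k$. We let $\mathcal{U}$ be a neighbourhood of $k_i$ in
$1+p^t\Z_p$ on which it is constant.

Fix a positive integer $k\in\mathcal{U}$, and from now on write $\kappa$ for
$\kappa^{(k)}$. By the choice of $\zeta$ and the separating property,
\begin{equation}\label{eq:nosmall}
\text{if $\rho(\fa)=\zeta$, or if $\rho(\fa)=1$ and $\fa\neq\OO$, then }N\fa>Q^\alpha .
\end{equation}
Let $l_0\geq0$ be minimal with $2^{l_0}\geq N(\fd^2\fn_\kappa)$, so that
$2^{l_0}\ll K^2$. We apply Lemma \ref{lem:afe} with $X=2^{l_0}Q$, which gives $Y\leq Q$.
Since
\[
V(y/2^{l_0})=V(y)+\sum_{l=1}^{l_0}G(y/2^l),
\]
every character $\chi$ that we are counting satisfies
\begin{equation}\label{eq:detect}
1\leq|B(\chi)|+|B^*(\chi)|+\sum_{l=1}^{l_0}|A_{2^lQ}(\chi)|,
\end{equation}
where
\[
B(\chi)=\sum_{\substack{\rho(\fa)=1\\ \fa\neq\OO}}
\frac{\lambda_\chi(\fa)}{N\fa^{1/2}}V\Big(\frac{N\fa}{Q}\Big),\qquad
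B^*(\chi)=\sum_{\rho(\fa)=\zeta}
\frac{\overline{\lambda_\chi(\fa)}}{N\fa^{1/2}}V^*\Big(\frac{N\fa}{Y}\Big).
\]
There are finitely many possibilities for $\chi_\infty$, so we may treat $V^*$ as
fixed. The terms of $B^*$ with $N\fa>Q^{1+\eps}$ contribute $O(Q^{-1})$, and in the
others we have $V^*(N\fa/Y)\ll Q^\eps$. By \eqref{eq:nosmall} and Lemmas
\ref{lem:sieve} and \ref{lem:fibre},
\[
\sum_{\chi\in X(\kappa,\fq)}\big(|B(\chi)|^2+|B^*(\chi)|^2\big)\ll Q^{1-\alpha^2/4+\eps}.
\]
By Proposition \ref{prop:long}, the corresponding sum for each $A_{2^lQ}$ is
$O(Q^{1-\alpha+\eps})$. As $l_0\ll\log Q$, the theorem follows on squaring
\eqref{eq:detect} and summing over $\chi$.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Non-vanishing in ray class groups}

\begin{thm}\label{thm:main}
Suppose that $\pi$ has even weight, and let $\delta_0=\alpha^2/(25d)$. Let
$\ff=p^n\fr$, where $\fr$ is an ideal prime to $p$ whose norm $R$ satisfies
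\[
\ex(\fr)\leq R^{\delta_0},\qquad R^{1/(1000d^2)}\leq p^n\leq R^{1/(500d^2)} .
\]
Then
\[
\#\{\chi\in X(\ff):L(\half,\pi\otimes\chi)=0\}\ll h(\ff)^{1-\delta_0}.
\]
\end{thm}

\begin{proof}
We may assume that $R$ is large. Since $h(\ff)\ll R^2$, it suffices to show that the
proportion of vanishing twists is $O(R^{-2\delta_0})$.

\medskip\noindent\emph{Step 1: Splitting the modulus.}
Write $\fr=\fr_S\fq_0$, with $\fr_S$ supported on $S$ and $\fq_0$ prime to $S$. Suppose
that $\fp^a\mid\fr_S$ and $\fp^a\cap\Z=\ell^j\Z$. Then $(\OO/\fp^a)^\times$ contains
$(\Z/\ell^j)^\times$, so $\ell^j$ divides $\ell^2\ex(\fr)$. Hence $\fr_S$ divides a fixed
multiple of $\ex(\fr)$, and $N\fr_S\ll R^{d\delta_0}$.

We group the characters in $X(\ff)$ according to their restriction $\kappa$ to
$\prod_{v\in S}\OO_v^\times$. Each group is a coset of $X(\fq_0)$, and is the disjoint
union of the sets $X(\kappa,\fq)$ with $\fq\mid\fq_0$. By \eqref{eq:classno}, its
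cardinality is
\begin{equation}\label{eq:fibresize}
h(\fq_0)\gg R^{1-2d\delta_0-\eps}.
\end{equation}
The conductor of $\kappa$ has norm $K\leq p^{nd}N\fr_S$. As $\delta_0\leq1/(1000d^2)$, we
have
\begin{equation}\label{eq:Ksmall}
K^{250d}\ll R^{3/4}.
\end{equation}

\medskip\noindent\emph{Step 2: Choosing the conjugates.}
Put
\[
e=2p\,f_\pi\,h^+\ex(\fr)\prod_{\fp\mid p}(N\fp-1)=p^te',\qquad p\nmid e' .
\]
Then $t\geq1$ and $p^t\ll R^{\delta_0}$. Every prime dividing $h(\ff)$ divides $e$. By
Corollary \ref{cor:galois}, the set of vanishing twists in $X(\ff)$ is therefore
preserved by the permutation $\chi\mapsto\chi^k$ whenever $k\equiv1\pmod e$.

Let $m=\lfloor n/4\rfloor$, so that $n-m\geq t$ and $p^m\gg R^{1/(4000d^2)}$. For
$\chi\in X(\ff)$, define
\[
\rho_\chi=\chi^{e'p^{n-m}} .
\]
The exponent is a multiple of $e$. It follows that $\rho_\chi$ is trivial on
$F_\infty^\times$ and unramified outside $p$. Its conductor divides $p^m$, since the
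$p^{n-m}$th power map sends $1+p^m\OO_p$ into $1+p^n\OO_p$. As $X(\fq_0)$ is killed by
$h^+\ex(\fr)$, the character $\rho_\chi$ depends only on $\kappa$, and we write it as
$\rho_\kappa$.

\medskip\noindent\emph{Step 3: Discarding degenerate characters.}
Call $\kappa$ \emph{good} if $\kappa_v(1+p^{3m})\neq1$ for all $v\mid p$ and
$\rho_\kappa$ is $R^\beta$-separating. The first condition implies that
$(\kappa,\rho_\kappa)$ is stable, as $m$ is large.

The group $\Psi$ of characters of $\Gamma/\Gamma^{p^{n-2}}$ acts on $X(\ff)$ by
twisting. Fix $\chi$, and choose $\psi\in\Psi$ uniformly at random. If
$\gamma\in\Gamma$ has index $I$, then $\psi(\gamma)$ takes any given value with
probability at most $Ip^{2-n}$. The equation $(\chi\psi)_v(1+p^{3m})=1$ prescribes the
value of $\psi$ at an element of index at most $dp^{3m}$, so it has probability
$O(p^{-m})$. For $N\fa<N\fb\leq R^\beta$, the equation
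$\rho_{\chi\psi}(\fa)=\rho_{\chi\psi}(\fb)$ prescribes the value of $\psi$ at
$(N\fa/N\fb)^{e'p^{n-m}}$. By Lemma \ref{lem:index}, this has probability
$O(R^{2p\beta}p^{-m})$. There are $O(R^{2\beta})$ such pairs of ideals. Thus the
proportion of $\chi\in X(\ff)$ whose restriction is not good is
\[
\ll R^{3p\beta}p^{-m}\ll R^{-1/(10000d^2)}\leq R^{-2\delta_0}.
\]

\medskip\noindent\emph{Step 4: Counting the zeros.}
Let $\kappa$ be good, and let $\fq\mid\fq_0$. If $N\fq<R^{4/5}$, then $X(\kappa,\fq)$ has
$O(R^{4/5})$ elements. Otherwise, by \eqref{eq:Ksmall} and the bound on $p^t$, Theorem
\ref{thm:count} applies to $(\kappa,\rho_\kappa)$, $\fq$ and $t$. Choose a positive
integer $k\in\mathcal{U}$ with $k\equiv1\pmod{e'}$. Then $k\equiv1\pmod e$. In
particular $k\equiv1\pmod{\ex(\fr)}$, so $\chi\mapsto\chi^k$ is an injection of
$X(\kappa,\fq)$ into $X(\kappa^{(k)},\fq)$. If $L(\half,\pi\otimes\chi)=0$, then by Step 2
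the central value also vanishes at
\[
\chi^k\rho_\kappa^j=\chi^{k+je'p^{n-m}}
\]
for every $j$. So Theorem \ref{thm:count} shows that $X(\kappa,\fq)$ contains
$O(R^{1-\alpha^2/5})$ vanishing twists.

We sum over the $O(R^\eps)$ divisors $\fq$ and compare with \eqref{eq:fibresize}. Among
the characters restricting to $\kappa$, the proportion of vanishing twists is
\[
\ll R^{-\alpha^2/5+2d\delta_0+\eps}=R^{-3d\delta_0+\eps}\ll R^{-2\delta_0}.
\]
Together with Step 3, this completes the proof.
\end{proof}

\subsection{Analytic ranks}

To apply this to the tower of the introduction, we need to know that the ideals
$\fr_x$ have small exponent.

\begin{lem}\label{lem:tower}
As $x\to\infty$, we have $\log N\fr_x\sim x$ and $\log\ex(\fr_x)=o(x)$.
\end{lem}

\begin{proof}
The first statement is the prime ideal theorem. For the second, note that
$\ex(\fr_x)$ divides the least common multiple of the integers $\varphi(\fp^a)$ with
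$N\fp^a\leq x$. Each prime $\ell$ thus contributes at most $\log x$ to its logarithm,
and the primes $\ell\leq\eps x$ contribute at most $(\eps+o(1))x$ in total. For large
$x$, a prime $\ell>\eps x$ can only occur if it divides some $N\fp-1$ with $N\fp\leq x$.
The primes $\fp$ of degree greater than one account for $O(\sqrt x)$ such $\ell$. For
the others, $j\ell+1$ is a prime for some $j\leq1/\eps$, and by Brun's sieve this
holds for $O_\eps(x/\log^2x)$ primes $\ell\leq x$. Hence
$\log\ex(\fr_x)\leq(\eps+o(1))x$ for every $\eps>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ithm:rank}]
Take $p=2$. By Lemma \ref{lem:tower}, and since $1/2<\log2<1$, the modulus $\ff_x$
satisfies the hypotheses of Theorem \ref{thm:main} for large $x$. This gives the
first bound. Now let $\pi$ be attached to $E$. Up to finitely many Euler factors,
which are finite and non-zero at the centre, we have
\[
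L(E/F_x,s)=\prod_{\chi\in X(\ff_x)}L(s-\half,\pi\otimes\chi).
\]
Each factor vanishes at $s=1$ to order $O(\log N\ff_x)$
\cite[Proposition 5.7]{IK04}, and $\log N\ff_x\ll\log h(\ff_x)$ by
\eqref{eq:fibresize}. Both bounds therefore hold with $\delta=\delta_0/2$.
\end{proof}

\begin{cor}\label{cor:solv}
Let $E/\Q$ be an elliptic curve without complex multiplication, and let $\eps>0$.
Every finite solvable Galois extension $F/\Q$ is contained in a finite solvable
Galois extension $M/\Q$ with $\ord_{s=1}L(E/M,s)\leq\eps[M:\Q]$.
\end{cor}

\begin{proof}
The curve is modular over $\Q$ \cite{BCDT01}, and hence over $F$ by base change
\cite{Lan80}; the base change is cuspidal because $E$ has no complex
multiplication. The ideal $\ff_x$ is stable under $\mathrm{Gal}(F/\Q)$, so $F_x/\Q$ is
Galois and solvable. Take $M=F_x$ with $x$ large.
\end{proof}

\subsection{Cyclotomic twists and $p$-adic $L$-functions}

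\begin{proof}[Proof of Theorem \ref{ithm:cyc}]
We show that any $\delta<\alpha^2/5$ works. After summing over the divisors of $\fq$, it
suffices to count the exceptional $\eta$ of conductor exactly $\fq$, and we may
assume that $Q=N\fq$ is large.

Let $m$ be maximal with $p^{250d^2(3m+2)}\leq Q$, so that $p^m\gg Q^{1/(750d^2)}$. Let
$\psi$ be a character of $\Gamma$ of order $p^{3m}$, let $\kappa$ be the restriction of
the associated Hecke character, and put $\rho=\psi^{p^{2m}}$. For $v\mid p$, the element
$(1+p^{3m-d})^{[F_v:\Q_p]}$ has index less than $p^{3m}$, so
$\kappa_v(1+p^{3m-d})\neq1$. The conductor of $\rho$ divides $p^{m+2}$. Hence
$(\kappa,\rho)$ is stable, and its size $K\leq p^{(3m+2)d}$ satisfies $K^{250d}\leq Q$.
Since $Q^{2p\beta}\leq p^m$, Lemma \ref{lem:index} shows that $\rho$ is
$Q^\beta$-separating.

Apply Theorem \ref{thm:count} with $t=1$, and fix a positive integer
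$k\in\mathcal{U}$. The map $\eta\mapsto\eta\psi^k$ embeds the characters of conductor
$\fq$ in $X(\kappa^{(k)},\fq)$. So for all but $O(Q^{1-\alpha^2/5})$ of them, there is a $j$
with $L(\half,\pi\otimes\eta\psi^k\rho^j)\neq0$. The character $\psi^k\rho^j$ is cyclotomic
and ramified at every prime above $p$, as required.
\end{proof}

If $\fq$ is the product of the primes outside $S$ of norm at most $x$, then
$h(\fq)=N\fq^{1-o(1)}$ by \eqref{eq:classno} and Lemma \ref{lem:tower}. In this case
the exceptional characters form a power-saving proportion of $X(\fq)$.

\begin{cor}\label{cor:padic}
Let $E/F$ be a modular elliptic curve with good ordinary reduction at every prime
above $p$, and let $\fq$ and $\delta$ be as in Theorem \ref{ithm:cyc}. For all but
$O(N\fq^{1-\delta})$ characters $\eta\in X(\fq)$, the cyclotomic $p$-adic $L$-function of
$E$ twisted by $\eta$ is non-zero, and $L(E,\eta\psi,1)\neq0$ for all but finitely many
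cyclotomic characters $\psi$.
\end{cor}

\begin{proof}
By \cite{Har87,Dep16}, this $p$-adic $L$-function is a bounded measure on a group
isomorphic to $\Z_p$. Its value at a cyclotomic character $\psi$ that is ramified at
every prime above $p$ vanishes if and only if $L(E,\eta\psi,1)$ does. Theorem
\ref{ithm:cyc} shows that the measure is non-zero for all but $O(N\fq^{1-\delta})$
characters $\eta$. By Weierstrass preparation, it then has only finitely many zeros.
\end{proof}

\section{Remarks on the moduli}\label{sec:remarks}

Theorem \ref{thm:main} does not cover every sequence of moduli, and both of its
hypotheses are used in an essential way. Our mean square estimates extend the sum
to all characters of $(\OO/\fq)^\times$, and so lose a factor equal to the size of the
image of the units. The condition on $\ex(\fr)$ keeps this loss small. The factor
$p^n$ must be large enough for its Galois orbits to make up for the loss, but small
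enough for the Hecke points of Section \ref{sec:long} to equidistribute. We have
made no attempt to optimise the exponents, and over $\Q$ they are much weaker than
those in \cite{Chi02,PT26}.

For the same reason, Theorem \ref{ithm:cyc} gives no information about a prescribed
twist $\eta$. In particular, we do not prove that the cyclotomic $p$-adic
$L$-function of a given elliptic curve over a general number field is non-zero.
Finally, the ranks in this paper are analytic ranks. The corresponding bound for
the Mordell--Weil rank of $E(F_x)$ would follow from the conjecture of Birch and
Swinnerton-Dyer.

\end{document}
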